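\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage{hyperref}

\newcommand*{\KK}{\mathrm{KK}}
\newcommand*{\RKK}{\mathrm{RKK}}
\newcommand*{\E}{\mathrm{E}}
\newcommand*{\KE}{\mathrm{KE}}
\newcommand*{\K}{\mathrm{K}}
\newcommand*{\Cst}{\mathrm{C}^*}
\newcommand*{\Cont}{\mathrm C}
\newcommand*{\Hils}{\mathcal H}
\newcommand*{\Hilm}{\mathcal E}
\newcommand*{\Bound}{\mathcal L}
\newcommand*{\Comp}{\mathcal K}
\newcommand*{\Toep}{\mathcal T}
\newcommand*{\CAR}{\mathcal U}
\newcommand*{\C}{\mathbb C}
\newcommand*{\R}{\mathbb R}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\F}{\mathbb F}
\newcommand*{\T}{\mathbb T}
\newcommand*{\Mat}{\mathbb M}
\newcommand*{\ID}{\mathrm{id}}
\newcommand*{\SL}{\mathrm{SL}}
\newcommand*{\diff}{\,\mathrm d}
\newcommand*{\norm}[1]{\lVert #1\rVert}
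\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\defeq}{\mathrel{\vcentcolon=}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Equivariant KK-Theory and E-Theory Differ on Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that the functor from \(\KK^G\) to \(\E^G\) kills a non-zero
  commutative object whenever the countable group~\(G\) has an
  infinite subgroup with property~(T).  For a connected Lie group and
  for its lattices, the two theories agree on nuclear
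  \(\Cst\)-algebras if and only if no non-compact simple factor has
  property~(T).  For an explicit arithmetic group, they already differ
  on a point.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Let \(G\) be a second countable locally compact group.  Kasparov's
theory \(\KK^G\) \cite{Kasparov} is linked to equivariant
\(\E\)-theory \cite{CH,GHT} by a functor
\[
c\colon \KK^G_*(A,B)\to\E^G_*(A,B).
\]
It is often easier to construct classes in~\(\E^G\), but results
in~\(\KK^G\) have more consequences.  So one wants to know when results
carry over from~\(\E^G\) to~\(\KK^G\).  Meyer~\cite{Meyer:KE} showed
that they do carry over from Dumitra\c{s}cu's intermediate
theory~\(\KE^G\) \cite{Dumitrascu}.  This article is about
\(\E^G\) itself.

Without a group action, \(c\) is bijective for
nuclear~\(A\)~\cite{CH}, and Skandalis showed that it is not bijective
in general \cite{Skandalis:nuclear,Skandalis:exact}.  With a group
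action, the question remains even for commutative algebras, because a
completely positive section need not be equivariant.  Kasparov and
Skandalis proved that \(c\) is bijective if \(A\) is nuclear and proper
\cite[Appendix]{KS}; see also~\cite{Meyer:survey}, and
\cite{Maghfoul,ElMorsli} for related exactness results.  Hence \(c\) is
bijective for all nuclear~\(A\) if \(G\) has a \(\gamma\)-element equal
to~\(1\), for instance, if \(G\) is a-T-menable~\cite{HK}.  The only
earlier counterexamples with nuclear~\(A\) that we know use Gromov's
non-exact groups (see \cite{HLS,Uuye}).  They are detected by the
failure of exactness of the reduced crossed product.  So they say
nothing about linear, hyperbolic or connected groups, or about
\(A=B=\C\).

Our first theorem shows that property~(T) always separates the two
theories.

\begin{theorem}
  \label{the:discrete}
  Let \(G\) be a countable group that contains an infinite subgroup
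  with property~\textup{(T)}.  There is a second countable locally
  compact \(G\)-space~\(Z\) with
  \[
  \KK^G_0(\Cont_0(Z),\Cont_0(Z))\neq0,\qquad
  \E^G_0(\Cont_0(Z),\Cont_0(Z))=0.
  \]
  Moreover, \(Z\) has an open invariant subset~\(Z_0\) such that
  \(\Cont_0(Z_0)\) and \(\Cont_0(Z\setminus Z_0)\) are equivariantly
  contractible.  Thus \(\KK^G\) is half-exact in neither variable, even
  when restricted to commutative \(\Cst\)-algebras.
\end{theorem}

For connected Lie groups and their lattices, we decide the question
completely.  The \emph{simple factors} of a connected Lie group are
those of the adjoint group of its quotient by the radical.

\begin{theorem}
  \label{the:Lie}
  Let \(G\) be a connected Lie group and let \(\Lambda\) be a closed
  subgroup of finite covolume, such as \(G\) itself or a lattice.  The
  following are equivalent:
  \begin{enumerate}
  \item \(c\colon\KK^\Lambda_*(A,B)\to\E^\Lambda_*(A,B)\) is bijective
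    for all nuclear~\(A\) and all~\(B\);
  \item this map is injective for all commutative \(A\) and~\(B\);
  \item no non-compact simple factor of~\(G\) has
    property~\textup{(T)};
  \item Kasparov's element~\(\gamma_G\) restricts to
    \(1\in\KK^\Lambda_0(\C,\C)\).
  \end{enumerate}
  If these conditions fail, then there is a \(\Lambda\)-space~\(Z\) as
  in Theorem~\ref{the:discrete}.
\end{theorem}

The new implication is (2)\(\Rightarrow\)(3).  It applies to
\(\SL_3(\R)\) and \(\mathrm{Sp}(n,1)\) for \(n\ge2\), and also to
lattices in \(\mathrm{SO}_0(4,1)\times\mathrm{SO}_0(3,2)\), which do
not have property~(T).

The third theorem shows that even Kasparov's representation ring may
differ from its analogue in \(\E\)-theory.  Let \(g\in\SL_n(\Z)\) act
on \(\Z^n\oplus\Z^n\) by \(g\oplus(g^{\mathsf T})^{-1}\), and dually on
the torus~\(\T^{2n}\).

\begin{theorem}
  \label{the:point}
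  Let \(n\ge3\) and \(\Gamma\defeq(\Z^n\oplus\Z^n)\rtimes\SL_n(\Z)\).
  Each of the maps
  \begin{align*}
    \KK^{\Gamma\times\Z}_0(\C,\C)&\to\E^{\Gamma\times\Z}_0(\C,\C),\\
    \KK^\Gamma_1(\C,\C)&\to\E^\Gamma_1(\C,\C),\\
    \KK^{\SL_n(\Z)}_1(\Cont(\T^{2n}),\C)&\to
    \E^{\SL_n(\Z)}_1(\Cont(\T^{2n}),\C)
  \end{align*}
  has an uncountable cokernel.
\end{theorem}

By~\cite{Meyer:KE}, \(\KK^G\) is a direct summand of~\(\KE^G\), and
\(\KE^G\to\E^G\) factors through~\(c\).  So the failures of injectivity
and surjectivity above also occur for \(\KE^G\to\E^G\).  We do not know
whether \(\gamma=1\) is necessary for the bijectivity of~\(c\) on
nuclear algebras for arbitrary groups, nor whether \(c\) is always
injective on \(\KK^G_*(\C,\C)\).

In Section~\ref{sec:codes}, we attach an error-correcting code~\(Y\) to
an infinite Kazhdan group.  Two jointly ergodic random words in~\(Y\)
are either equal or far apart.  Nevertheless, there are ergodic measures
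that live outside a subcode~\(X\) and concentrate near it.  In
Section~\ref{sec:index}, we use the first property to count how often a
Kasparov cycle contains the identity correspondence over one of these
measures.  The count is homotopy invariant.  It is~\(1\) for the
identity and eventually~\(0\) for a cycle supported outside~\(X\).
Section~\ref{sec:groups} deduces Theorems \ref{the:discrete}
and~\ref{the:Lie}.  Section~\ref{sec:point} proves
Theorem~\ref{the:point} by a different argument.

The idea of using Kazhdan projections against exactness is due to
Skandalis.  Manuilov and Thomsen~\cite{MT} used property~(T) to find
extensions that are not invertible up to homotopy.  Ioana, Spaas and
Wiersma~\cite{ISW} obstructed lifting properties of group
\(\Cst\)-algebras by projective representations like those in
Section~\ref{sec:point}.  Our code is a Tanner code~\cite{Tanner}, and
its distance is estimated as in Sipser and Spielman~\cite{SS};
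parity check codes are studied as dynamical systems in~\cite{ABS}.
Isolation of the diagonal among joinings is a form of Popa's rigidity
for actions (see~\cite{Ioana}), and Lemma~\ref{lem:isolated} uses an
argument of Ioana and Shalom~\cite{IS}.

\section{Codes on Kazhdan groups}
\label{sec:codes}

Coefficient algebras are separable and trivially graded, spaces are
second countable, locally compact and Hausdorff, and crossed products
are full.  An \emph{ergodic measure} is an invariant ergodic Borel
probability measure.

Let \(\Gamma\) be an infinite countable group with property~(T).  Let
\(p\in\Cst(\Gamma)\) be the Kazhdan projection, which acts in each
unitary representation as the projection onto the invariant vectors.
It is the norm limit of the powers of the average over a finite
symmetric generating set that contains~\(1\).  So there are an even
number~\(d\) and \(s_1,\dotsc,s_d\in\Gamma\), possibly with
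repetitions, such that
\begin{equation}
  \label{eq:gap}
  \Bigl\lVert\frac1d\sum_{i=1}^d s_i-p\Bigr\rVert\le\frac14.
\end{equation}
Let \(\F\) be a finite field with at least \(d\) elements.

\begin{lemma}
  \label{lem:code}
  There are a compact metrisable Abelian group~\(Y\) with an action
  of~\(\Gamma\) by automorphisms, a continuous, equivariant, surjective
  homomorphism \(\partial\colon Y\to\F^\Gamma\) onto the full shift,
  and a clopen subset \(U\subseteq Y\setminus\{0\}\) such that
  \(m(U)\ge1/8\) for each ergodic measure \(m\neq\delta_0\) on~\(Y\).
\end{lemma}

\begin{proof}
  Fix \(d\) distinct points of~\(\F\).  Let
  \(C\subset C'\subseteq\F^d\) consist of the values at these points
  of the polynomials of degree less than~\(d/2\) and at most~\(d/2\),
  respectively.  Then \(C'/C\cong\F\).  A non-zero word in~\(C'\) has
  at least \(d/2\) non-zero entries.  So has a non-zero word in the
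  annihilator~\(C^\perp\), because \(C\) surjects onto any \(d/2\)
  coordinates by interpolation.

  Let \(\Gamma\) act on \(\F^{\Gamma\times\{1,\dotsc,d\}}\) by
  \((hy)(g,i)\defeq y(h^{-1}g,i)\).  Put
  \[
  L_g(y)\defeq\bigl(y(g,i)\bigr)_{i=1}^d,\qquad
  R_g(y)\defeq\bigl(y(gs_i^{-1},i)\bigr)_{i=1}^d.
  \]
  Then \(L_g(hy)=L_{h^{-1}g}(y)\), and similarly for~\(R_g\).  Define
  \begin{gather*}
    Y\defeq\{y\mid L_g(y),R_g(y)\in C'\text{ for all }g\in\Gamma\},\\
    (\partial y)(g)\defeq L_g(y)+C\in C'/C,\qquad
    U\defeq\{y\in Y\mid L_1(y)\neq0\}.
  \end{gather*}

  To see that \(\partial\) is surjective, it suffices to show that the
  map
  \[
  \F^{\Gamma\times\{1,\dotsc,d\}}\to
  (\F^d/C)^\Gamma\times(\F^d/C)^\Gamma,\qquad
  y\mapsto\bigl((L_g(y)+C)_g,(R_g(y)+C)_g\bigr),
  \]
  is surjective.  Its image is compact.  So we must show that no
  non-zero, finitely supported linear functional vanishes on the image.
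  Such a functional is given by families \(a_g,b_g\in C^\perp\) with
  finite supports \(P,Q\subseteq\Gamma\) and
  \(a_g(i)+b_{gs_i}(i)=0\) for all \(g,i\).  Let \(N\) be the number of
  pairs \((g,i)\) with \(a_g(i)\neq0\).  This is also the number of
  pairs with \(b_g(i)\neq0\).  The right regular representation has no
  invariant vectors, so \eqref{eq:gap} gives
  \[
  \frac d2\max\{\abs P,\abs Q\}\le N
  \le\abs{\{(g,i)\mid g\in P,\ gs_i\in Q\}}
  \le\frac d4\sqrt{\abs P\,\abs Q}.
  \]
  Hence \(P=Q=\emptyset\).

  Now let \(m\) be an ergodic measure on~\(Y\).  Put
  \(U'\defeq\{y\in Y\mid R_1(y)\neq0\}\),
  \(u\defeq\max\{m(U),m(U')\}\), and
  \[
  w\defeq\sum_{i=1}^d m\{y\mid y(1,i)\neq0\}
  =\sum_{i=1}^d m\{y\mid y(s_i^{-1},i)\neq0\}.
  \]
  The two sums are the expected numbers of non-zero entries of \(L_1\)
  and~\(R_1\).  Therefore, \(du/2\le w\le d\,m(U)\).  If
  \(y(1,i)\neq0\), then \(y\in U\cap s_iU'\).  Since \(m\) is ergodic,
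  \(p\) acts on \(L^2(m)\) as the projection onto the constants.  So
  \eqref{eq:gap} gives
  \[
  \frac{du}2\le w\le\sum_{i=1}^d m(U\cap s_iU')
  \le d\Bigl(u^2+\frac u4\Bigr).
  \]
  Thus \(u=0\) or \(u\ge1/4\).  In the first case, all~\(L_g\) vanish
  almost surely, that is, \(m=\delta_0\).  In the second case,
  \(m(U)\ge u/2\ge1/8\).
\end{proof}

The following definition records what we need from this code.

\begin{definition}
  \label{def:rigid}
  Let \(V\) be a \(\Gamma\)-space and \(O\subseteq V\) an open invariant
  subset.  We call \((V,O)\) a \emph{rigid pair} for~\(\Gamma\) if
  there are a sequence~\((\nu_k)\) of ergodic measures on~\(V\), a
  function \(f\in\Cont_0(V\times V)\) with \(0\le f\le1\), and
  \(a\in(0,1)\), such that
  \begin{description}
  \item[R1] \(\lim_{k\to\infty}\nu_k(K)=0\) for each compact subset
    \(K\subseteq O\);
  \item[R2] \(f(v,v)=1\) for \(\nu_k\)-almost all~\(v\), for each~\(k\);
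  \item[R3] \(\int f\diff m\le a\) for each ergodic measure~\(m\) on
    \(V\times V\) that vanishes on the diagonal and whose second
    marginal is one of the~\(\nu_k\).
  \end{description}
\end{definition}

Let \(X\defeq\ker\partial\).  We attach a cone to~\(Y\) along~\(X\):
\begin{equation}
  \label{eq:V}
  V\defeq(Y\times\{0\})\cup(X\times[0,1))\subseteq Y\times[0,1),\qquad
  O\defeq(Y\setminus X)\times\{0\}.
\end{equation}
Then \(V\setminus O=X\times[0,1)\), with \(\Gamma\) acting trivially
on~\([0,1)\).

\begin{lemma}
  \label{lem:rigid}
  The pair \((V,O)\) in~\eqref{eq:V} is rigid.
\end{lemma}

\begin{proof}
  For \(k\ge2\), let \(\beta_k\) be the Bernoulli measure
  on~\(\F^\Gamma\) for which each coordinate is~\(1\) with
  probability~\(1/k\) and \(0\) otherwise.  It is ergodic and has no
  atom at~\(0\) because \(\Gamma\) is infinite.  The Haar measures on
  the cosets of~\(X\) lift~\(\beta_k\) to an invariant measure on~\(Y\).
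  Almost every ergodic component of this lift is mapped to~\(\beta_k\)
  by~\(\partial\).  Let \(\nu_k\) be such a component, viewed as a
  measure on \(Y\times\{0\}\).  Then \(\nu_k(X\times\{0\})=0\).  A
  compact subset of \(Y\setminus X\) is covered by finitely many of the
  open sets \(\{y\mid(\partial y)(g)\neq0\}\).  Each of them has
  measure~\(1/k\).  This gives~(R1).

  Define
  \[
  f\bigl((y,t),(y',t')\bigr)\defeq
  (1-t)(1-t')\,1_{Y\setminus U}(y-y').
  \]
  Condition~(R2) holds because \(0\notin U\).  Let \(m\) be as in~(R3).
  Its image under \(y-y'\) is an ergodic measure on~\(Y\).  If this
  were~\(\delta_0\), then almost surely \(y=y'\notin X\), and hence
  \(t=t'=0\).  This is impossible because \(m\) vanishes on the
  diagonal.  So Lemma~\ref{lem:code} gives \(\int f\diff m\le7/8\).
\end{proof}

\section{An index for Kasparov cycles}
\label{sec:index}

To treat lattices, we need cycles that depend on a parameter in a
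\(\Gamma\)-space~\(\Omega\).  For Theorem~\ref{the:discrete}, it
suffices to let \(\Omega\) be a point.  A cycle for Kasparov's group
\(\RKK^\Gamma_0(\Omega;A,B)\) is a triple \((\Hilm,\varphi,F)\).  Here
\(\Hilm\) is a countably generated, graded, equivariant Hilbert
\(\Cont_0(\Omega,B)\)-module, \(\varphi\) is an equivariant
representation of~\(A\) by even operators, and \(F\in\Bound(\Hilm)\) is
odd.  For \(x\in A\) and \(g\in\Gamma\), the operators
\[
[F,\varphi(x)],\quad (F-F^*)\varphi(x),\quad
(F^2-1)\varphi(x),\quad (gF-F)\varphi(x)
\]
must become compact after multiplication with any element
of~\(\Cont_0(\Omega)\).  Homotopies are cycles with \(\Cont([0,1],B)\)
instead of~\(B\).  These groups are the morphisms of a category
\(\RKK^\Gamma(\Omega)\) (see \cite[Section~2]{Kasparov}).

\begin{proposition}
  \label{pro:no_inverse}
  Let \((V,O)\) be a rigid pair for a countable group~\(\Gamma\) with
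  property~\textup{(T)}, and let \(\Omega\) be a \(\Gamma\)-space with
  an invariant probability measure.  Then the inclusion
  \(e\colon\Cont_0(O)\to\Cont_0(V)\) has no right inverse in
  \(\RKK^\Gamma(\Omega)\).
\end{proposition}

The proof needs a compactness lemma.  Let \(W\) be a \(\Gamma\)-space
with an ergodic measure~\(\nu\).  Let \(I\) be a point or the
interval~\([0,1]\), and let \(\Hilm\) be a countably generated,
equivariant Hilbert \(\Cont_0(W\times I)\)-module.  Form the Hilbert
\(\Cont(I)\)-module
\[
\Hils\defeq\Hilm\otimes_{\Cont_0(W\times I)}
\bigl(L^2(W,\nu)\otimes\Cont(I)\bigr).
\]
Its fibre~\(\Hils_t\) at \(t\in I\) is the direct integral over~\(\nu\)
of the fibres~\(\Hilm_{w,t}\).  The diagonal action of~\(\Gamma\) and
the action of~\(\Comp(\Hilm)\) combine to a non-degenerate
representation~\(\pi\) of \(\Comp(\Hilm)\rtimes\Gamma\) on~\(\Hils\).
We extend~\(\pi\) to multipliers and write \(p\) for~\(\pi(p)\).

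\begin{lemma}
  \label{lem:compact}
  \begin{enumerate}
  \item If \(\eta,\eta'\in\Hils_t\) are invariant, then
    \(\langle\eta(w),\eta'(w)\rangle=\langle\eta,\eta'\rangle\) for
    \(\nu\)-almost all~\(w\).
  \item Multiplication by a bounded continuous function~\(h\) on~\(W\)
    satisfies \(\norm{p\,h}\le\norm{h}_{L^2(\nu)}\).
  \item If \(x\in\Comp(\Hilm)\rtimes\Gamma\), then
    \(p\,\pi(x)\in\Comp(\Hils)\).
  \end{enumerate}
\end{lemma}

\begin{proof}
  The function in~(1) is invariant and integrable, so it is constant
  almost everywhere.  Hence
  \(\norm{\bar h\eta}=\norm{h}_{L^2(\nu)}\norm\eta\) for
  invariant~\(\eta\).  This gives~(2).

  For \(\xi\in\Hilm\), let
  \(T_\xi\colon L^2(\nu)\otimes\Cont(I)\to\Hils\) be the operator
  \(h\mapsto\xi\otimes h\).  The operators \(T_\xi T_{\xi'}^*\) span a
  dense subspace of \(\pi(\Comp(\Hilm))\).  So (3) follows if
  \(pT_\xi\) is compact or, equivalently, if
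  \(R\defeq T_\xi^*pT_\xi\) is compact.

  Fix \(t\in I\) and an orthonormal basis~\((\eta_j)\) of~\(p\Hils_t\).
  By~(1), the vectors~\(\eta_j(w)\) are orthonormal for almost
  all~\(w\).  Bessel's inequality gives
  \[
  \sum_j\norm{T_\xi^*\eta_j}^2
  =\int\sum_j\abs{\langle\xi(w,t),\eta_j(w)\rangle}^2\diff\nu(w)
  \le\norm\xi^2.
  \]
  Thus the fibre~\(R_t\) is of trace class.  For \(g\in\Gamma\), the
  operator \(T_\xi^*\pi(g)T_\xi\) is translation by~\(g\) followed by
  multiplication with
  \(\langle\xi,g\xi\rangle\in\Cont_0(W\times I)\).  Its fibres depend
  norm-continuously on~\(t\).  Since \(p\) is a norm limit of elements
  of the group ring, \(t\mapsto R_t\) is norm-continuous as well.  So
  \(R\in\Cont(I,\Comp(L^2(\nu)))\), as desired.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:no_inverse}]
  Let \(\nu_k\), \(f\) and~\(a\) be as in Definition~\ref{def:rigid}.
  Choose an ergodic measure~\(\mu\) on~\(\Omega\).  Let
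  \(\tilde\nu_k\) be an ergodic component of \(\nu_k\times\mu\) with
  marginals \(\nu_k\) and~\(\mu\).  Choose
  \(\chi\in\Cont_{\mathrm c}(\Omega)\) with \(0\le\chi\le1\) and
  \(b\defeq\int\chi\diff\mu>a\).  Let \(\psi\colon[0,1]\to[0,1]\) be
  continuous, equal to~\(0\) on \([0,a]\), and equal to~\(1\) on
  \([b,1]\).  Define
  \[
  \tilde f\defeq f\otimes\chi,\qquad
  z\defeq\psi(p\tilde fp)\in
  \Cont_0(V\times V\times\Omega)\rtimes\Gamma.
  \]
  It will be crucial that \(z\) does not depend on~\(k\).

  Let \((\Hilm,\varphi,F)\) be a cycle for
  \(\RKK^\Gamma_0(\Omega;\Cont_0(V),\Cont_0(V\times I))\).  Let \(V^+\)
  be the one-point compactification of~\(V\).  The unital extension
  of~\(\varphi\) and the module structure combine to a non-degenerate
  representation of \(\Cont_0(V^+\times V\times\Omega)\) on~\(\Hilm\).
  Thus \(z\) and~\(F\) act as multipliers of
  \(\Comp(\Hilm)\rtimes\Gamma\).  For
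  \(x\in\Cont_0(V\times V\times\Omega)\rtimes\Gamma\), the elements
  \([F,x]\), \(x(F^2-1)\) and \(x(F-F^*)\) belong to
  \(\Comp(\Hilm)\rtimes\Gamma\).  Indeed, for elementary tensors times
  group elements this follows from the conditions on a cycle, and these
  elements span a dense subspace.  In particular,
  \[
  x_1\defeq FzF-z,\qquad x_2\defeq z(F-F^*)
  \]
  belong to \(\Comp(\Hilm)\rtimes\Gamma\).  Let \(\Hils_k\)
  and~\(\pi_k\) be defined as above for \(W=V\times\Omega\) and the
  measure~\(\tilde\nu_k\).

  We claim that \(q_k\defeq\pi_k(z)\) is a projection with
  \(q_k\le p\).  This may be checked in each fibre over~\(I\).  Let
  \(Q\) be the spectral projection in this fibre for the closed
  invariant subset
  \(\{(v,v,\omega)\}\subseteq V^+\times V\times\Omega\).  It commutes
  with~\(p\) and~\(\tilde f\).  The spectral measure~\(m_\eta\) of an
  invariant unit vector~\(\eta\) is an invariant probability measure
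  on \(V^+\times V\times\Omega\).  Its marginal on \(V\times\Omega\)
  is~\(\tilde\nu_k\) by Lemma~\ref{lem:compact}(1).  If \(Q\eta=\eta\),
  then \(\langle\eta,\tilde f\eta\rangle=b\) by~(R2).  Suppose that
  \(Q\eta=0\), and decompose the image of~\(m_\eta\) on
  \(V^+\times V\) into ergodic components.  Almost every component has
  second marginal~\(\nu_k\) and vanishes on the diagonal.  It lives
  either on \(\{\infty\}\times V\), where \(f\) vanishes, or on
  \(V\times V\), where (R3) applies.  So
  \(\langle\eta,\tilde f\eta\rangle\le a\).  Therefore, \(p\tilde fp\)
  is the sum of \(b\cdot pQ\) and a positive operator of norm at
  most~\(a\) on the range of \(p(1-Q)\).  Thus
  \begin{equation}
    \label{eq:q}
    q_k=pQ
  \end{equation}
  in each fibre, and the claim follows.

  The odd operator \(F_k\defeq q_k\pi_k(F)q_k\) on \(q_k\Hils_k\)
  satisfies
  \begin{equation}
    \label{eq:Fk}
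    F_k^2-q_k=q_k\pi_k(x_1)q_k,\qquad
    F_k-F_k^*=q_k\pi_k(x_2)q_k.
  \end{equation}
  Both operators are compact by Lemma~\ref{lem:compact}(3) because
  \(q_k=q_kp\).  So \((q_k\Hils_k,F_k)\) is a cycle for
  \(\KK_0(\C,\Cont(I))\).  The construction commutes with evaluation at
  points of~\(I\).  Hence the graded Fredholm index of~\(F_k\) is a
  well-defined map
  \[
  \ind_k\colon\RKK^\Gamma_0(\Omega;\Cont_0(V),\Cont_0(V))\to\Z.
  \]

  The identity is represented by \(\Hilm=\Cont_0(V\times\Omega)\) and
  \(F=0\).  Here \(\Hils_k=L^2(\tilde\nu_k)\) is even and \(Q=1\).
  By~\eqref{eq:q}, \(q_k\) is the projection onto the constants.  So
  \(\ind_k(\ID)=1\) for all~\(k\).

  Now let \(r\in\RKK^\Gamma_0(\Omega;\Cont_0(V),\Cont_0(O))\).  The
  composite \(e\circ r\) is represented by a cycle whose module~\(\Hilm\)
  is a Hilbert module over the ideal \(\Cont_0(O\times\Omega)\).  Hence
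  \(\Cont_0(O)\) acts non-degenerately on
  \(\Comp(\Hilm)\rtimes\Gamma\).  Choose
  \(h\in\Cont_{\mathrm c}(O)\) with \(0\le h\le1\) and
  \(\norm{x_1-hx_1}<1/2\).  Then \eqref{eq:Fk} and
  Lemma~\ref{lem:compact}(2) give
  \[
  \norm{F_k^2-q_k}\le\norm{p\,\pi_k(x_1)}
  <\frac12+\norm{x_1}\,\nu_k(\supp h)^{1/2}.
  \]
  By~(R1), the right hand side is less than~\(1\) for large~\(k\).
  Then \(F_k\) is invertible, and \(\ind_k(e\circ r)=0\).  Thus
  \(e\circ r\neq\ID\).
\end{proof}

\section{Discrete groups, Lie groups and lattices}
\label{sec:groups}

Let \(\Gamma\) be a discrete subgroup of a second countable locally
compact group~\(S\), and let \(o\in S/\Gamma\) be the base point.  We
call~\(o\) \emph{isolated} if there are \(a'<1\), an open
neighbourhood~\(N\) of \(1\in S\) that maps injectively
to~\(S/\Gamma\), and \(\chi\in\Cont_{\mathrm c}(No)\) with
\(0\le\chi\le1\) and \(\chi(o)=1\), such that
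\(\int\chi\diff m\le a'\) for all \(\Gamma\)-ergodic measures
\(m\neq\delta_o\) on~\(S/\Gamma\).

\begin{lemma}
  \label{lem:isolated}
  The base point is isolated if \(S\) is discrete, and also if \(S\) is
  a connected, non-compact simple Lie group and \(\Gamma\) is a lattice.
\end{lemma}

\begin{proof}
  An ergodic measure other than~\(\delta_o\) has no atom at the fixed
  point~\(o\).  So for discrete~\(S\) we may take \(N=\{1\}\).

  In the second case, let \(B\) be an open ball around~\(0\) in the Lie
  algebra~\(\mathfrak s\) on which \(\xi\mapsto\exp(\xi)o\) is a chart.
  Put \(N_j\defeq\exp(j^{-1}B)o\setminus\{o\}\).  If \(o\) is not
  isolated, then there are \(\Gamma\)-invariant probability
  measures~\(m_j\) with \(m_j(N_j)\to1\).  Map~\(N_1\) to the projective
  space \(\mathbb P(\mathfrak s)\) by \(\exp(\xi)o\mapsto[\xi]\).  For
  \(g\in\Gamma\), we have \(g\exp(\xi)o=\exp(\Ad_g\xi)o\), and
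  \(\Ad_g(j^{-1}B)\subseteq B\) for large~\(j\).  Moreover,
  \(m_j(N_j\mathbin\triangle gN_j)\to0\).  So any weak limit point of
  the images of \(m_j|_{N_j}\) is a \(\Gamma\)-invariant probability
  measure on \(\mathbb P(\mathfrak s)\).  Averaging its translates
  over~\(S/\Gamma\) gives an \(S\)-invariant one.

  If \(\xi\in\mathfrak s\) is nilpotent, then every orbit of
  \(\Ad(\exp t\xi)\) in \(\mathbb P(\mathfrak s)\) converges for
  \(t\to\infty\).  By Poincar\'e recurrence, our measure lives on the
  fixed points of this flow, which are the lines that commute
  with~\(\xi\).  The nilpotent elements span~\(\mathfrak s\) because it
  is simple and non-compact.  So the measure lives on central lines.
  There are none, a contradiction.
\end{proof}

\begin{lemma}
  \label{lem:induce}
  If the base point of~\(S/\Gamma\) is isolated and \((V,O)\) is rigid
  for~\(\Gamma\), then so is \((S\times_\Gamma V,S\times_\Gamma O)\).
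\end{lemma}

\begin{proof}
  The fibre over~\(o\) is a closed \(\Gamma\)-invariant copy of~\(V\),
  and we keep the measures~\(\nu_k\) on it.  The space \(N\times V\)
  embeds as an open subset into \(S\times_\Gamma V\).  Define
  \[
  f'([g,v],[g',v'])\defeq\chi(go)\chi(g'o)f(v,v')
  \qquad\text{for }g,g'\in N,
  \]
  and extend~\(f'\) by zero.  Conditions (R1) and~(R2) are inherited.
  Let \(m\) be as in~(R3).  If the image of its first marginal
  in~\(S/\Gamma\) is~\(\delta_o\), then \(m\) lives on \(V\times V\), and
  \(\int f'\diff m\le a\).  Otherwise, \(\int f'\diff m\le a'\).
\end{proof}

Now assume that \(\Gamma\) is infinite with property~(T), and let
\((V,O)\) be the pair in~\eqref{eq:V}.  Put
\(V_S\defeq S\times_\Gamma V\) and \(O_S\defeq S\times_\Gamma O\).  The
mapping cone of the inclusion \(e\colon\Cont_0(O_S)\to\Cont_0(V_S)\) is
\(\Cont_0(Z)\) for the \(S\)-space
\[
Z\defeq\{(v,s)\in V_S\times(0,1]\mid s<1\text{ or }v\in O_S\}.
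\]
The open subset \(Z_0\defeq O_S\times(0,1]\) has the complement
\[
Z\setminus Z_0=(S\times_\Gamma X)\times[0,1)\times(0,1).
\]
Each of these two spaces has a half-open interval with trivial action as
a factor.  So \(\Cont_0(Z_0)\) and \(\Cont_0(Z\setminus Z_0)\) are
equivariantly contractible.  Let \(H\) be any second countable locally
compact group that acts on~\(Z\) through a homomorphism \(H\to S\).
Since \(\E^H\) is half-exact~\cite{GHT}, \(\Cont_0(Z)\) is a zero object
in~\(\E^H\).  If it is a zero object in~\(\KK^H\), then \(e\) is
invertible in~\(\KK^H\) by the Puppe sequence.  We are going to exclude
this.

\begin{proof}[Proof of Theorem~\ref{the:discrete}]
  Let \(S=G\) and let \(\Gamma\subseteq G\) be an infinite subgroup with
  property~(T).  The pair \((V_S,O_S)\) is rigid for~\(\Gamma\) by
  Lemmas \ref{lem:rigid}, \ref{lem:isolated} and~\ref{lem:induce}.  By
  Proposition~\ref{pro:no_inverse} with \(\Omega\) a point, \(e\) is not
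  invertible in~\(\KK^\Gamma\).  Hence it is not invertible
  in~\(\KK^G\), and \(\KK^G_0(\Cont_0(Z),\Cont_0(Z))\neq0\).  Both
  functors \(\KK^G_0(\Cont_0(Z),-)\) and \(\KK^G_0(-,\Cont_0(Z))\) vanish
  on the ideal and on the quotient in the extension
  \(\Cont_0(Z_0)\rightarrowtail\Cont_0(Z)\twoheadrightarrow
  \Cont_0(Z\setminus Z_0)\), but not in the middle.  So neither is
  half-exact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:Lie}]
  Clearly, (1) implies~(2).  Assume that (3) fails.  Then \(G\) has a
  non-compact, adjoint, simple quotient~\(S\) with property~(T).  Choose
  a lattice \(\Gamma\subseteq S\)~\cite{Borel}.  It is infinite and has
  property~(T).  As before, \((V_S,O_S)\) is rigid for~\(\Gamma\).  We
  let \(G\) and~\(\Lambda\) act on it through \(G\to S\).

  By the Levi decomposition, the universal covering \(\tilde S\to S\)
  lifts to a homomorphism \(\tilde S\to G\).  Let
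  \(\tilde\Gamma\subseteq\tilde S\) be the preimage of~\(\Gamma\).  The
  group~\(\tilde S\) and its lattice~\(\tilde\Gamma\) have property~(T)
  \cite[Theorems 1.7.11 and 1.7.1]{BHV}.  The pair \((V_S,O_S)\) is
  rigid for~\(\tilde\Gamma\) because \(\tilde\Gamma\) acts
  through~\(\Gamma\).

  Suppose that \(e\) is invertible in~\(\KK^\Lambda\).  Kasparov's
  induction functor \cite[Section~3]{Kasparov} then shows that \(e\) is
  invertible in \(\RKK^G(G/\Lambda)\).  Pulling back along
  \(\tilde\Gamma\to G\), we find that it is invertible in
  \(\RKK^{\tilde\Gamma}(G/\Lambda)\).  This contradicts
  Proposition~\ref{pro:no_inverse} because \(G/\Lambda\) carries an
  invariant probability measure.  So \(\Cont_0(Z)\) is non-zero
  in~\(\KK^\Lambda\) and zero in~\(\E^\Lambda\).  This proves that (2)
  implies~(3), and also the last statement of the theorem.

  The remaining implications are known.  Assume~(3).  The quotient
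  of~\(G\) by its largest normal amenable subgroup is a product of groups
  locally isomorphic to \(\mathrm{SO}(n,1)\) or \(\mathrm{SU}(n,1)\)
  \cite[Section~3.5]{BHV}.  This product is a-T-menable, so its
  \(\gamma\)-element is~\(1\)~\cite{HK}.  The pull-back of the
  \(\gamma\)-element along a quotient map with amenable kernel
  is~\(\gamma_G\) \cite[Theorem~5.9]{Kasparov}.  Thus (4) holds.

  Finally, \(\gamma_G\) factors in~\(\KK^G\) through
  \(P\defeq\Cont_0(T^*(G/K))\) for a maximal compact subgroup~\(K\)
  \cite[Sections 4--5]{Kasparov}.  If (4) holds, then every
  \(\Lambda\)-\(\Cst\)-algebra~\(A\) is a retract of \(A\otimes P\)
  in~\(\KK^\Lambda\).  For nuclear~\(A\), the algebra \(A\otimes P\) is
  nuclear and proper.  So \(c\) is bijective with first variable
  \(A\otimes P\) by \cite[Appendix]{KS}, and hence also with first
  variable~\(A\).
\end{proof}

\section{Trivial coefficients}
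\label{sec:point}

We first show that the \(\K\)-homology of certain full group
\(\Cst\)-algebras is much smaller than their \(\E\)-homology.

\begin{proposition}
  \label{pro:cokernel}
  Let \(\tilde\Gamma\) be a countable group with property~\textup{(T)},
  let \(\zeta\in\tilde\Gamma\) be central, and put
  \(\Gamma\defeq\tilde\Gamma/\langle\zeta\rangle\).  Assume that there
  are finite-dimensional irreducible unitary representations
  \((\sigma_k,H_k)\) of~\(\tilde\Gamma\) for \(k\ge2\) such that the
  scalars \(\sigma_k(\zeta)\) are distinct, different from~\(1\), and
  converge to~\(1\).  Then
  \(c\colon\KK_1(\Cst\Gamma,\C)\to\E_1(\Cst\Gamma,\C)\) has an
  uncountable cokernel.
\end{proposition}

\begin{proof}
  We construct a homomorphism~\(\theta\) on \(\E_1(\Cst\Gamma,\C)\) that
  vanishes on the image of~\(c\) and has uncountable range.  Let
  \(p\) be the Kazhdan projection of~\(\tilde\Gamma\), and let
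  \(u_g\in\Cst\Gamma\) be the image of \(g\in\tilde\Gamma\).

  Let \(\CAR\) be the UHF algebra of type~\(2^\infty\).  Its standard
  matrix subalgebras give a unital embedding
  \(\CAR\to\prod_k\Mat_{2^k}/\bigoplus_k\Mat_{2^k}\).  Let
  \(D_0\subseteq\prod_k\Mat_{2^k}\) be the preimage of~\(\CAR\).  Put
  \(N_k\defeq\Bound(\bar H_k)\otimes\Mat_{2^k}\), and view \(D_0\)
  inside \(\prod_kN_k\).  Let \(D\subseteq\prod_kN_k\) be the separable
  \(\Cst\)-algebra generated by \(\bigoplus_kN_k\), by~\(D_0\), and by
  the unitaries \(w_g\defeq(\bar\sigma_k(g)\otimes1)_k\) for
  \(g\in\tilde\Gamma\).

  Let \(P\in\Cst\Gamma\otimes_{\max}D\) be the image of~\(p\) under the
  representation \(g\mapsto u_g\otimes w_g\).  It commutes with
  \(1\otimes D_0\).  Its image in \(\Cst\Gamma\otimes N_k\) vanishes
  because \(\zeta\) acts there by a scalar different from~\(1\).  So
  \(P\) annihilates \(1\otimes\bigoplus_kN_k\).  Hence there is a
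  well-defined \(^*\)-homomorphism
  \[
  j\colon\CAR\to\Cst\Gamma\otimes_{\max}D,\qquad
  j(x)\defeq P\cdot(1\otimes\tilde x),
  \]
  where \(\tilde x\in D_0\) lifts~\(x\).  The minimal tensor product
  \(\Cst\Gamma\otimes_{\min}D\) embeds into
  \(\prod_k\Cst\Gamma\otimes N_k\).  So \(j\) becomes zero in it.  Define
  \[
  \theta\colon\E_1(\Cst\Gamma,\C)\to\E_1(\CAR,D),\qquad
  \theta(y)\defeq(y\otimes_{\max}\ID_D)\circ j.
  \]
  If \(y\) comes from~\(\KK\), then \(y\otimes_{\max}\ID_D\) is the
  composite of \(y\otimes_{\min}\ID_D\) with the quotient map from the
  maximal to the minimal tensor product.  Thus \(\theta\circ c=0\).

  For an infinite set \(M\subseteq\{2,3,\dotsc\}\), let
  \((\sigma_M,H_M)\) be the direct sum of the~\(\sigma_k\) for
  \(k\in M\).  Since \(\sigma_M(\zeta)-1\) is compact, \(\sigma_M\)
  induces a \(^*\)-homomorphism from \(\Cst\Gamma\) to the Calkin
  algebra.  It is the Busby invariant of an extension
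  \[
  \Comp(H_M)\rightarrowtail\Toep_M\twoheadrightarrow\Cst\Gamma,
  \qquad \Toep_M\subseteq\Bound(H_M)\oplus\Cst\Gamma.
  \]
  Let \(y_M\in\E_1(\Cst\Gamma,\C)\) be its class.  The class of an
  extension is natural and compatible with maximal tensor
  products~\cite{GHT}.  So \(\theta(y_M)\) is the class of the extension
  \[
  \Comp(H_M)\otimes D\rightarrowtail\Toep'_M\twoheadrightarrow\CAR,
  \]
  where \(\Toep'_M\subseteq(\Toep_M\otimes_{\max}D)\oplus\CAR\) is the
  pull-back along~\(j\).

  Let \(P_M\in\Toep_M\otimes_{\max}D\) be the image of~\(p\) under
  \(g\mapsto(\sigma_M(g),u_g)\otimes w_g\).  It lifts~\(P\).  A
  projection~\(x\) in a standard matrix subalgebra of~\(\CAR\) lifts to a
  projection \(\tilde x\in D_0\), and then
  \((P_M(1\otimes\tilde x),x)\) is a projection in~\(\Toep'_M\).  Since
  \(\K_1(\CAR)=0\), we get an exact sequence
  \begin{equation}
    \label{eq:K_extension}
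    0\to\K_0(D)\to\K_0(\Toep'_M)\to\Z[1/2]\to0.
  \end{equation}
  Here \(\pi_M\defeq[(P_M,1)]\) lifts~\(1\).  We have
  \(\E_1(\CAR,D)=\KK_1(\CAR,D)\) because \(\CAR\) is nuclear.  By the
  Universal Coefficient Theorem~\cite{RS}, the class
  of~\eqref{eq:K_extension} in \(\mathrm{Ext}(\Z[1/2],\K_0(D))\) depends
  only on~\(\theta(y_M)\).

  The coordinate map \(D\to N_k\) gives a \(^*\)-homomorphism
  \(\Toep'_M\to\Toep_M\otimes N_k\).  Its image lies in
  \(\Comp(H_M)\otimes N_k\) because \(j\) vanishes in
  \(\Cst\Gamma\otimes N_k\).  Taking ranks for all~\(k\), we get a
  homomorphism
  \[
  r_M\colon\K_0(\Toep'_M)\to\prod_k\Z.
  \]
  Its restriction to \(\K_0(D)\) is independent of~\(M\).  The image of
  this restriction is a countable group~\(L\) because \(D\) is
  separable.  The \(k\)th entry of \(r_M(\pi_M)\) is \(2^k\) times the
  dimension of the space of invariant vectors in
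  \(\sigma_M\otimes\bar\sigma_k\).  So Schur's Lemma gives
  \(r_M(\pi_M)=(2^k\,1_M(k))_k\).

  Suppose that \(\theta(y_M)=\theta(y_{M'})\).  Then there is an
  equivalence \(\Theta\colon\K_0(\Toep'_M)\to\K_0(\Toep'_{M'})\) between
  the extensions~\eqref{eq:K_extension}.  The map
  \(r_{M'}\circ\Theta-r_M\) vanishes on~\(\K_0(D)\).  So it factors
  through a homomorphism \(\Z[1/2]\to\prod_k\Z\), which must be zero.
  Since \(\Theta(\pi_M)-\pi_{M'}\in\K_0(D)\), it follows that
  \[
  \bigl(2^k(1_M(k)-1_{M'}(k))\bigr)_k\in L.
  \]
  For fixed~\(M\), only countably many~\(M'\) satisfy this.  Hence
  \(\theta\) has uncountable range.
\end{proof}

\begin{lemma}
  \label{lem:descent}
  Let \(H\) be a countable group and \(A\) an \(H\)-\(\Cst\)-algebra.
  The cokernel of \(\KK^H_*(A,\C)\to\E^H_*(A,\C)\) surjects onto the
  cokernel of \(\KK_*(A\rtimes H,\C)\to\E_*(A\rtimes H,\C)\).
\end{lemma}

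\begin{proof}
  Let \(\varepsilon\colon\Cst H\to\C\) be the trivial representation.
  Descent gives maps \(x\mapsto\varepsilon\circ(x\rtimes H)\) in both
  theories, and they commute with~\(c\).  It remains to show that the map
  \(\E^H_*(A,\C)\to\E_*(A\rtimes H,\C)\) is surjective.  Give
  \(A\rtimes H\) the trivial action.  Let
  \(\delta\in\KK^H_0(A,A\rtimes H)\) be the class of the Hilbert module
  \(A\rtimes H\), on which \(A\) and~\(H\) act by left multiplication.
  Then \(\delta\rtimes H\) is the class of the dual coaction
  \(A\rtimes H\to(A\rtimes H)\otimes_{\max}\Cst H\).  So
  \((\ID\otimes\varepsilon)\circ(\delta\rtimes H)=\ID\).  View
  \(y\in\E_*(A\rtimes H,\C)\) as an equivariant class for the trivial
  actions.  Then \(y\rtimes H=y\otimes_{\max}\ID\), and
  \[
  \varepsilon\circ\bigl((y\circ\delta)\rtimes H\bigr)
  =y\circ(\ID\otimes\varepsilon)\circ(\delta\rtimes H)=y.\qedhere
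  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:point}]
  Let \(\mathcal N\) be the Heisenberg group \(\Z^n\times\Z^n\times\Z\)
  with the product
  \[
  (a,b,l)(a',b',l')\defeq(a+a',b+b',l+l'+b\cdot a').
  \]
  Let \(g\in\SL_n(\Z)\) act on it by
  \((a,b,l)\mapsto(ga,(g^{\mathsf T})^{-1}b,l)\).  Put
  \(\tilde\Gamma\defeq\mathcal N\rtimes\SL_n(\Z)\) and
  \(\zeta\defeq(0,0,1)\).  Then \(\zeta\) is central and
  \(\tilde\Gamma/\langle\zeta\rangle=\Gamma\).

  The group \(\Z^n\rtimes\SL_n(\Z)\) has property~(T) for
  \(n\ge3\)~\cite{BHV}.  Hence both normal subgroups~\(\Z^n\)
  of~\(\Gamma\) have relative property~(T), and so has their sum.  The
  quotient \(\SL_n(\Z)\) has property~(T) as well, so \(\Gamma\) has
  property~(T).  The group~\(\Gamma\) is perfect and \(\zeta\) is a
  commutator.  So \(\tilde\Gamma\) is a perfect central extension
  of~\(\Gamma\), and it has property~(T) by
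  \cite[Theorem~1.7.11]{BHV}.

  Let \(\omega_k\defeq\exp(2\pi\mathrm i/k)\) and
  \(H_k\defeq\ell^2((\Z/k)^n)\).  The formulas
  \[
  (\sigma_k(a,b,l)\xi)(x)\defeq\omega_k^{\,l+b\cdot(x-a)}\xi(x-a),\qquad
  (\sigma_k(g)\xi)(x)\defeq\xi(g^{-1}x)
  \]
  define a representation of~\(\tilde\Gamma\) with
  \(\sigma_k(\zeta)=\omega_k\).  It is irreducible because translations
  and multiplication operators generate \(\Bound(H_k)\).  So
  Proposition~\ref{pro:cokernel} applies to
  \(\Cst\Gamma\cong\Cont(\T^{2n})\rtimes\SL_n(\Z)\).  Now
  Lemma~\ref{lem:descent} gives the statements about the second and third
  maps.

  Finally, \(\Cst(\Gamma\times\Z)=\Cst\Gamma\otimes\Cont(\T)\) has the
  suspension of \(\Cst\Gamma\) as a direct summand in~\(\KK\).  So the
  cokernel of~\(c\) on \(\KK_0(\Cst(\Gamma\times\Z),\C)\) is uncountable
  as well.  Lemma~\ref{lem:descent} gives the statement about the first
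  map.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABS}
T.~Austin, L.~Bowen and C.~Shriver, \emph{Algebraic dynamical systems
from LDPC codes satisfy a strong negation of the weak Pinsker property},
arXiv:2312.17387.

\bibitem{BHV}
B.~Bekka, P.~de~la Harpe and A.~Valette, \emph{Kazhdan's property (T)},
New Mathematical Monographs 11, Cambridge University Press, 2008.

\bibitem{Borel}
A.~Borel, \emph{Compact Clifford--Klein forms of symmetric spaces},
Topology \textbf{2} (1963), 111--122.

\bibitem{CH}
A.~Connes and N.~Higson, \emph{D\'eformations, morphismes asymptotiques
et \(K\)-th\'eorie bivariante}, C. R. Acad. Sci. Paris S\'er. I Math.
\textbf{311} (1990), 101--106.

\bibitem{Dumitrascu}
C.~D. Dumitra\c{s}cu, \emph{On an intermediate bivariant theory for
\(C^*\)-algebras, I}, arXiv:math/0211160.

\bibitem{ElMorsli}
D.~El~Morsli, \emph{Semi-exactitude du bifoncteur de Kasparov pour les
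actions moyennables}, C. R. Math. Acad. Sci. Paris \textbf{341} (2005),
217--222.

\bibitem{GHT}
E.~Guentner, N.~Higson and J.~Trout, \emph{Equivariant \(E\)-theory for
\(C^*\)-algebras}, Mem. Amer. Math. Soc. \textbf{148} (2000), no.~703.

\bibitem{HK}
N.~Higson and G.~Kasparov, \emph{\(E\)-theory and \(KK\)-theory for
groups which act properly and isometrically on Hilbert space}, Invent.
Math. \textbf{144} (2001), 23--74.

\bibitem{HLS}
N.~Higson, V.~Lafforgue and G.~Skandalis, \emph{Counterexamples to the
Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002),
330--354.

\bibitem{Ioana}
A.~Ioana, \emph{Relative property (T) for the subequivalence relations
induced by the action of \(\SL_2(\Z)\) on \(\T^2\)}, Adv. Math.
\textbf{224} (2010), 1589--1617.

\bibitem{IS}
A.~Ioana and Y.~Shalom, \emph{Rigidity for equivalence relations on
homogeneous spaces}, Groups Geom. Dyn. \textbf{7} (2013), 403--417.

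\bibitem{ISW}
A.~Ioana, P.~Spaas and M.~Wiersma, \emph{Cohomological obstructions to
lifting properties for full \(C^*\)-algebras of property (T) groups},
Geom. Funct. Anal. \textbf{30} (2020), 1402--1438.

\bibitem{Kasparov}
G.~G. Kasparov, \emph{Equivariant \(KK\)-theory and the Novikov
conjecture}, Invent. Math. \textbf{91} (1988), 147--201.

\bibitem{KS}
G.~Kasparov and G.~Skandalis, \emph{Groups acting properly on ``bolic''
spaces and the Novikov conjecture}, Ann. of Math. (2) \textbf{158}
(2003), 165--206.

\bibitem{Maghfoul}
M.~Maghfoul, \emph{Semi-exactitude du bifoncteur de Kasparov
\'equivariant}, \(K\)-Theory \textbf{16} (1999), 245--276.

\bibitem{MT}
V.~Manuilov and K.~Thomsen, \emph{On the lack of inverses to
\(C^*\)-extensions related to property T groups}, Canad. Math. Bull.
\textbf{50} (2007), 268--283.

\bibitem{Meyer:survey}
R.~Meyer, \emph{Categorical aspects of bivariant K-theory},
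arXiv:math/0702145.

\bibitem{Meyer:KE}
R.~Meyer, \emph{Comparison of KE-theory and KK-theory},
arXiv:1503.04012.

\bibitem{RS}
J.~Rosenberg and C.~Schochet, \emph{The K\"unneth theorem and the
universal coefficient theorem for Kasparov's generalized \(K\)-functor},
Duke Math. J. \textbf{55} (1987), 431--474.

\bibitem{SS}
M.~Sipser and D.~A. Spielman, \emph{Expander codes}, IEEE Trans. Inform.
Theory \textbf{42} (1996), 1710--1722.

\bibitem{Skandalis:nuclear}
G.~Skandalis, \emph{Une notion de nucl\'earit\'e en \(K\)-th\'eorie
(d'apr\`es J.~Cuntz)}, \(K\)-Theory \textbf{1} (1988), 549--573.

\bibitem{Skandalis:exact}
G.~Skandalis, \emph{Le bifoncteur de Kasparov n'est pas exact}, C. R.
Acad. Sci. Paris S\'er. I Math. \textbf{313} (1991), 939--941.

\bibitem{Tanner}
R.~M. Tanner, \emph{A recursive approach to low complexity codes}, IEEE
Trans. Inform. Theory \textbf{27} (1981), 533--547.

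\bibitem{Uuye}
O.~Uuye, \emph{A note on the K\"unneth theorem for nonnuclear
\(C^*\)-algebras}, arXiv:1111.7228.

\end{thebibliography}
\end{document}
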